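\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jy}{\langle y\rangle}

\title[The H\"older conjecture for nonlocal transport]{Liouville comparison and the H\"older conjecture for the C\'ordoba--C\'ordoba--Fontelos equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $\theta_t+u\theta_x=0$ on the line, where $u_x=-\Lambda^\beta\theta$. Silvestre and Vicol conjectured that its vanishing viscosity solutions obey an a priori bound in $C^{\beta/2}$ at positive times. We disprove this for every $\beta\in(0,1]$, including the C\'ordoba--C\'ordoba--Fontelos case $\beta=1$. In Lagrangian coordinates the equation is the Liouville equation plus a remainder of one sign. Comparison with Liouville's solution and an entropy identity then produce self-similar profiles of H\"older exponent below $\beta/2$, without computer assistance. For small $\beta$ we also obtain breakdown from smooth data under dissipation $\Lambda^\gamma$ with $\gamma>\beta/2$, where global regularity had been expected.
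\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Background}
C\'ordoba, C\'ordoba and Fontelos~\cite{CCF} showed that a scalar transported by its own Hilbert transform can lose smoothness in finite time. Their equation has become a standard model for the surface quasi-geostrophic equation and for vortex sheets. It is the case $\beta=1$ of the family
\begin{equation}\label{eq:main}
\theta_t+u\theta_x+\nu\Lambda^\gamma\theta=0,\qquad u=\partial_x\Lambda^{\beta-2}\theta,\qquad x\in\R,
\end{equation}
where $\Lambda=(-\partial_x^2)^{1/2}$ and $\nu\ge0$. The sign of $u$ is immaterial, since $\theta$ may be replaced by $-\theta$.

For $\beta=1$ and $\nu>0$, smooth solutions are global when $\gamma\ge1$~\cite{CCF,Dong} and can break down when $\gamma<\frac12$~\cite{LR,Kiselev}. For general $\beta$ the known breakdown arguments likewise stop at $\gamma=\beta/2$; see~\cite{SV,LR2}.

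Silvestre and Vicol~\cite{SV} proposed an explanation. The inviscid equation has the cusp solution $-|x|^{\beta/2}-Ct$, and they conjectured that nothing worse can form: vanishing viscosity limits should satisfy an a priori bound in $C^{\beta/2}$ at every positive time. (Their parameter is $s=\beta-1$.) Since $C^{\beta-\gamma}$ is the critical space for~\eqref{eq:main}, the corresponding bound with dissipation would give global regularity for $\gamma>\beta/2$.

For $\beta=1$, the derivative $\theta_x$ solves a generalized Constantin--Lax--Majda equation. A smooth self-similar profile was constructed by Huang, Qin, Wang and Wei~\cite{HQWW}, and asymptotically self-similar breakdown from $C_c^\infty$ data by Huang and Li~\cite{HL}. See~\cite{HTW} for singular profiles. Numerically the stable smooth profile has H\"older exponent about $0.54$, in agreement with the conjecture. However, the computations in~\cite{WLGB,Wang} found unstable profiles with exponents near $0.38$ and $0.32$, and thus predict that the conjecture fails for $\beta=1$. To our knowledge no proof of its failure has been given for any $\beta$.

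\subsection{Main Contributions}
Our first result settles the conjecture, in the negative, for the original equation and for all its less singular versions.

\begin{theorem*}[Theorem~\ref{thm:holder} and Corollary~\ref{cor:SV}]
Let $0<\beta\le1$, $\nu=0$ and
\[
\frac{\beta}{2+\beta^2/100}<\alpha\le1 .
\]
There are smooth solutions of~\eqref{eq:main} on $0\le t\le1$, with $0\le\theta_0\le1$ supported in $[-1,1]$, for which $[\theta(1)]_{C^\alpha}$ is arbitrarily large. In particular the conjectured $C^{\beta/2}$ bound is false.
\end{theorem*}

For $\beta=1$ this rules out every exponent above $100/201$. Our second result crosses the expected threshold for the dissipative equation.

\begin{theorem*}[Theorem~\ref{thm:diss}]
Let $\beta>0$ be sufficiently small, $\nu>0$ and $0<\gamma\le\frac\beta2+\frac{\beta^2}{25}$. Then some solution of~\eqref{eq:main} with datum in $C_c^\infty(\R)$ breaks down in finite time.
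\end{theorem*}

The proofs have three ingredients.

\subsection*{Comparison with the Liouville equation}
We take our starting point from Bauer, Preston and Valletta~\cite{BPV}. They wrote radial Euler--Arnold equations in Lagrangian coordinates, chose a quantity for which the nonlocal interaction has a sign, and compared it, as a function of the label, with the explicit solution of the Liouville equation. The same solvable equation underlies Elgindi's model for the Euler equations~\cite{Elgindi}.

For even monotone solutions of~\eqref{eq:main}, with flow $X(t,r)$, the right quantity is $(X/r)^\beta$. The interaction kernel is then Liouville's step function plus a positive remainder $k$. A self-similar profile that behaves like $|y|^{\beta/G_0}$ at zero and like $|y|^{\beta/c}$ at infinity satisfies
\[
(c-1)^2=(1-G_0)^2+2Q ,
\]
where $Q>0$ is the quadratic form of $k$. For the Liouville equation $Q=0$, so that $c<2$, which is exactly the conjectured bound. We show that the remainder can push $c$ past $2$.

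\subsection*{An entropy identity}
We prescribe $c>2$ and leave the order of vanishing at the origin free. The difficulty is that the self-similar velocity might stagnate away from the origin, producing a singular front. An entropy identity shows that a front requires $Q\ge G_0$. For $c$ close to $2$ this is incompatible with the formula above.

\subsection*{From profiles to compactly supported data}
The profiles are unbounded and may be unstable. We cut them off and correct finitely many modes. This step follows the method of Merle, Rapha\"el, Rodnianski and Szeftel~\cite{MRRS}; see~\cite{HQS} for a related selection argument in one dimension.

\subsection{Structure of the Article}
Section~\ref{sec:back} collects the properties of the kernel and a stable manifold lemma. Section~\ref{sec:comp} contains the general comparison result, which we use in Section~\ref{sec:exist} to construct profiles. The two main theorems are proved in Section~\ref{sec:break}, and Section~\ref{sec:concl} lists what remains open. The appendices prove the two technical lemmas of Section~\ref{sec:back}.

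\section{Analytic background material}\label{sec:back}
Throughout, $0<\beta\le1$. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants, and $\jy=(1+y^2)^{1/2}$. We fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

\subsection{Even solutions and the Liouville equation}
Let $\theta$ be even and $u$ odd. Put $\vartheta=C_\beta(\theta(t,0)-\theta)$, with $C_\beta>0$ chosen so that
\begin{equation}\label{eq:ux}
u_x(x)=\frac12\,\mathrm{p.v.}\!\int_\R\frac{\sgn(x-y)}{|x-y|^\beta}\,\vartheta_x(y)\,dy .
\end{equation}
For $x=e^s$ set $a(s)=x^{-\beta}\vartheta(x)$ and $\mu[a]=a'+\beta a=x^{1-\beta}\vartheta_x$. Integrating~\eqref{eq:ux} gives
\[
\frac ux=-K*\mu[a],\qquad K(\sigma)=\frac{e^{-\sigma}}2\int_{|1-e^\sigma|}^{1+e^\sigma}z^{-\beta}\,dz .
\]
Hence the inviscid equation reads
\begin{equation}\label{eq:log}
a_t=(K*\mu[a])\,\mu[a].
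\end{equation}
Let $\alpha_0=1$ and $\alpha_j=\beta(\beta+1)\cdots(\beta+2j-1)/(2j+1)!$. The binomial series yields
\begin{equation}\label{eq:k}
K=\mathbf 1_{\{\sigma<0\}}+k,\qquad
k(\sigma)=\begin{cases}\sum_{j\ge1}\alpha_je^{2j\sigma},&\sigma<0,\\[2pt]
\sum_{j\ge0}\alpha_je^{-(2j+1+\beta)\sigma},&\sigma>0.\end{cases}
\end{equation}
Thus $k$ is positive, belongs to $L^1\cap L^2$, and decreases with $|\sigma|$ on each half-line.

Suppose that $\vartheta_0'\ge0$ on $(0,\infty)$, and let $X(t,r)$ be the flow of $u$. Since $\vartheta$ is transported and $k>0$, the quantity $q=(X/r)^\beta$ satisfies
\[
\partial_t\log q(t,r)\le-\int_r^\infty\frac{z_0(r')}{q(t,r')}\,dr',\qquad z_0(r)=\beta r^{-\beta}\vartheta_0'(r).
\]
Dropping $k$ turns this into an equality. The result is the Liouville equation in the form used in~\cite{BPV}, with solution $q=(1-\frac t2\int_r^\infty z_0)^2$.

\subsection{Estimates for the kernel}
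If $\beta<1$, then $K$ is continuous and $K'\in L^1$. If $\beta=1$, then
\begin{equation}\label{eq:Kprime}
-K'=\tfrac12\,\mathrm{p.v.}(\coth\sigma-\sgn\sigma)+k .
\end{equation}
In both cases convolution with $K'$ is bounded on $L^2$.

Define $\Gamma=\beta(1-K)-K'$, so that
\[
\Gamma*f=(1-K)*\mu[f]=f+\beta\int_{-\infty}^sf-k*\mu[f].
\]
For $j\ge1$ it follows that
\begin{equation}\label{eq:Gamma}
\|\Gamma*f\|_{L^\infty}+\|(\Gamma*f)'\|_{H^{j-1}}\le C\big(\|f\|_{L^1}+\|f\|_{H^j}\big).
\end{equation}
We can split $\Gamma=\Gamma_0+\Gamma_1$, where $|\Gamma_1(\sigma)|\le C\min(1,e^{2\sigma})$ and $\Gamma_0$ has compact support. For $\beta<1$ we take $\Gamma_0=\chi\Gamma\in L^1$. For $\beta=1$ we have $\Gamma=\frac12(1+\coth\sigma)$, and we take the odd kernel $\Gamma_0=\frac12\chi\coth\sigma$.

The following two inequalities are proved in Appendix~\ref{app:kernel}.

\begin{lemma}\label{lem:kernel}
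\textup{(a)} If $0\le\mu\in L^2(\R)$, then
\[
-\int\mu\,(K'*\mu)\le\min(1+\beta,\,2-\beta)\int\mu\,(k*\mu).
\]
\textup{(b)} There is a bounded, nonincreasing, absolutely continuous function $\phi$ on $\R$, independent of $\beta$, such that for almost every $s$ and all $g>0$,
\[
\frac{2-\beta}{\beta}\big(K(-s)-1\big)+\phi(s)(1-g)+\phi'(s)\,g\le(g-1)\log g .
\]
\end{lemma}

\subsection{A stable manifold lemma}
Let $Z\subset Y$ be real Hilbert spaces with continuous inclusion, and let $\mathcal D\subset Z$ be a subspace that is dense in $Y$. Consider an equation
\begin{equation}\label{eq:abs}
\zeta_\tau=\cL\zeta+N(\tau,\zeta)
\end{equation}
in which $N$ depends on a small parameter $\nu\ge0$. We call a quadratic form compact if it is represented by a compact operator.

\begin{lemma}\label{lem:stable}
Suppose that there are $\kappa,C>0$, independent of $\nu$, with the following properties.
\begin{enumerate}
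\item[(H1)] $\cL$ generates a strongly continuous semigroup on $Y$, and $\langle\cL\zeta,\zeta\rangle_Y+\kappa\|\zeta\|_Y^2$ is bounded above by a compact quadratic form.
\item[(H2)] For data in a fixed small ball of $Z$, given at any time $\tau\ge0$, equation~\eqref{eq:abs} has a unique solution in $Z$ for one unit of time. It depends continuously on the data in the norm of $Y$, and
\begin{align*}
\|N(\tau,\zeta)\|_Y&\le C\big(\|\zeta\|_Z^2+\nu e^{-\kappa\tau}\big),\\
\tfrac d{d\tau}\|\zeta\|_Z&\le-\kappa\|\zeta\|_Z+C\big(\|\zeta\|_Y+\nu e^{-\kappa\tau}\big).
\end{align*}
\end{enumerate}
Then there are a finite-dimensional space $F\subset\mathcal D$ and constants $\varrho<1$ and $C_1$ such that the following holds for small $\varepsilon>0$. If $\|\zeta_*\|_Z\le\varepsilon$ and $\nu\le\varepsilon^2$, then~\eqref{eq:abs} has a global solution with $\zeta(0)\in\zeta_*+F$ and $\|\zeta(\tau)\|_Z\le C_1\varepsilon\varrho^\tau$.
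\end{lemm a}

This is a version of the Lyapunov--Perron construction that tolerates a loss of derivatives. The proof is in Appendix~\ref{app:stable}.

\section{The general comparison result}\label{sec:comp}
Fix a number $G_0$ and suppose that $b(\tau,s)$ solves
\begin{equation}\label{eq:resc}
b_\tau=\beta b-(G_0+\Gamma*b)\,\mu[b].
\end{equation}
Define $\ell(\tau)$ and $t(\tau)$ by $\ell(0)=1$, $t(0)=0$ and
\begin{equation}\label{eq:ell}
\frac{\ell'}{\ell}=-G_0-\beta\int b\,ds,\qquad t'=e^{\beta\tau}\ell^\beta .
\end{equation}
Direct substitution in~\eqref{eq:log} shows that
\begin{equation}\label{eq:unscale}
\vartheta(t(\tau),x)=e^{-\beta\tau}\,|x/\ell|^\beta\,b\big(\tau,\log|x/\ell|\big)
\end{equation}
solves the inviscid equation. Self-similar solutions thus correspond to stationary solutions of~\eqref{eq:resc}. We first study these with the velocity truncated from below.

Let $0<\eta<1$ and $0<\log(1/\eta)$, and assume in addition that $\log(1/\eta)\ge\sup\phi$. A \emph{truncated profile} is a positive function $a\in C^1(\R)\cap L^1(\R)$ tending to zero at $\pm\infty$, together with a continuous function $G$ and a number $G_0$, such that
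\begin{equation}\label{eq:prof}
\mu=\frac{\beta a}{\max(G,\eta)},\qquad a'=(1-G)\mu,\qquad G=G_0+(1-K)*\mu .
\end{equation}
If $G\ge\eta$ we call it a \emph{profile}. In that case $\mu=\mu[a]$ and $a$ is stationary for~\eqref{eq:resc}. We use the notation
\[
m(s)=\int_{-\infty}^s\mu,\qquad c=G_0+m(\infty),\qquad Q=\int\mu\,(k*\mu).
\]
Then $G=G_0+m-k*\mu$ tends to $G_0$ at $-\infty$ and to $c$ at $+\infty$. Since $a$ is positive and vanishes at both ends, $G_0\le1\le c$. Finally let
\[
f_\eta(g)=(g-1)\int_1^g\frac{dz}{\max(z,\eta)} .
\]
This function is nonnegative, decreases on $(-\infty,1]$, and equals $(g-1)\log g$ for $g\ge\eta$.

\begin{theorem}\label{thm:comp}
Every truncated profile satisfies
\begin{align}
(c-1)^2&=(1-G_0)^2+2Q,\label{eq:I}\\
\beta\int_{G_0}^1f_\eta(g)\,dg&\le\min(1+\beta,\,2-\beta)\,Q,\label{eq:II}\\
G&\ge G_0-Q\quad\text{on }\R.\label{eq:III}
\end{align}
\end{theorem}

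\begin{proof}
Integrating the equation for $a'$ gives
\[
0=\int(1-G_0-m)\mu\,ds+Q=\tfrac12(1-G_0)^2-\tfrac12(1-c)^2+Q,
\]
which is~\eqref{eq:I}.

Next define the entropy $E=\int f_\eta(G)\mu\,ds$. We have $G'=-K'*\mu\in L^2$, and an integration by parts gives
\[
\int\mu G'=\beta\int a\,\frac{d}{ds}\int_1^{G}\frac{dz}{\max(z,\eta)}=\beta E .
\]
By Lemma~\ref{lem:kernel}(a),
\begin{equation}\label{eq:E}
\beta E\le\min(1+\beta,\,2-\beta)\,Q .
\end{equation}
Because $k>0$, the function $G$ lies below $G_0+m$, which is the corresponding profile of the Liouville equation. Hence $f_\eta(G)\ge f_\eta(G_0+m)$ wherever $G_0+m\le1$. Integrating with respect to $m$ gives $E\ge\int_{G_0}^1f_\eta$, and~\eqref{eq:II} follows.

By translation invariance it suffices to prove~\eqref{eq:III} at $s=0$. We claim that
\begin{equation}\label{eq:dual}
\frac{2-\beta}\beta\big(K(-s)-1\big)+\phi\,(1-G)+\frac{\phi'}{\beta}\max(G,\eta)\le f_\eta(G).
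\end{equation}
Where $G\ge\eta$, this follows from Lemma~\ref{lem:kernel}(b), since $\phi'/\beta\le\phi'$. When $G$ is lowered below $\eta$, the left side increases by $\phi\,(\eta-G)$, and the right side by at least $(\eta-G)\log(1/\eta)$. This proves the claim.

Multiply~\eqref{eq:dual} by $\mu$ and integrate. The terms containing $\phi$ add up to $(\phi a)'$, whose integral is zero. Using~\eqref{eq:E}, we obtain
\[
G_0-G(0)=\int\big(K(-s)-1\big)\mu(s)\,ds\le\frac{\beta E}{2-\beta}\le Q.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:reg}
Consider a profile with $c>1$. Set $n=\beta/G_0$, $h=\beta/c$ and $\Theta=e^{\beta s}a$. Then $n>\beta$, the function $G$ is smooth, and $G'\in H^j$ for all $j$. Moreover $G\Theta_s=\beta\Theta$, and
\[
\Theta\asymp e^{ns}\quad(s\le0),\qquad \Theta\asymp e^{hs}\quad(s\ge0).
\]
\end{lemma}

\begin{proof}
If $a,\mu\in H^j$, then $G'=-K'*\mu$ and $a'=\mu-\beta a$ lie in $H^j$. Hence $a$ and $\mu=\beta a/G$ lie in $H^{j+1}$, and the regularity follows by induction.

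Suppose that $G_0=1$. Then $a'/a=\beta/G-\beta\to0$ as $s\to-\infty$. Thus $a(s+\sigma)\le Ce^{|\sigma|/2}a(s)$ for all $\sigma$ and all sufficiently negative $s$, and so $k*\mu=O(a)$ there. On the other hand $a/m\to0$, because $a'/m'=1-G\to0$. It follows that $G>1$ near $-\infty$, which contradicts $a>0$ and $a(-\infty)=0$. Hence $G_0<1$.

Now $a'/a$ tends to $n-\beta>0$ at $-\infty$ and to $h-\beta<0$ at $+\infty$. Therefore $\mu$ decays exponentially, and $G$ approaches its limits exponentially. Integrating $\Theta_s/\Theta=\beta/G$ completes the proof.
\end{proof}

\section{Existence of profiles}\label{sec:exist}
As in~\cite{HQWW} we use Schauder's theorem, but our independent variable is the Lagrangian label $\xi=m/m(\infty)$. For $G\in C[0,1]$ of mean one, define
\begin{gather*}
A(\xi)=\int_0^\xi(1-G),\qquad
d(\xi,\xi')=\int_{\xi'}^{\xi}\frac{\max(G,\eta)}{\beta A_+}\in[-\infty,\infty],\\
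L[G](\xi)=\int_0^1k\big(d(\xi,\xi')\big)\,d\xi',
\end{gather*}
where $k(\pm\infty)=0$. Since $A$ is Lipschitz, $d(\xi,\xi')$ is infinite for $\xi\neq\xi'$ unless both points lie in the same component of $\{A>0\}$. In particular $L[G]=0$ wherever $A\le0$. The monotonicity of $k$ gives
\begin{equation}\label{eq:Lbound}
0\le L[G]\le\|k\|_{L^1}\,\sup\frac{\beta A_+}{\max(G,\eta)} .
\end{equation}

\begin{lemma}\label{lem:L}
\textup{(a)} The map $L$ is continuous and compact from bounded sets of functions of mean one into $C[0,1]$.

\textup{(b)} If $G$ has mean one and $G=G_0+S(\xi-L[G])$ with $S>0$, then there is a truncated profile with $c=G_0+S$ whose velocity is a reparametrization of $G$.
\end{lemma}

\begin{proof}
(a) On a bounded set, $A$ is uniformly Lipschitz and $|d|\ge|\xi-\xi'|/C$. If $A(\xi)\le\delta$, then $|d(\xi,\xi')|\ge C^{-1}\log(1+|\xi-\xi'|/\delta)$. Hence $L[G](\xi)\to0$ uniformly as $\delta\to0$.

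If $A(\xi_1)\ge\delta/2$ and $|\xi_1-\xi_2|\ll\delta$, then $\sigma=d(\xi_1,\xi_2)=O(|\xi_1-\xi_2|/\delta)$. Using $d$ as the variable of integration, we find
\[
|L[G](\xi_1)-L[G](\xi_2)|\le C\|k(\cdot+\sigma)-k\|_{L^1}.
\]
These two facts give equicontinuity. If $G_j\to G$ uniformly, then $d_j\to d$ pointwise; where $d$ is infinite this is Fatou's lemma. Continuity follows by dominated convergence.

(b) Suppose that $A$ is not positive on $(0,1)$. Then it has a nonpositive minimum at an interior point $\xi_0$, where $G=1$ and $L[G]=0$. For $\xi<\xi_0$ we get $G(\xi)\le G_0+S\xi<G_0+S\xi_0=1$. Thus $A(\xi_0)>0$, a contradiction. Consequently $s=d(\xi,\frac12)$ maps $(0,1)$ onto $\R$. The functions $a=SA$ and $\mu=S\,d\xi/ds$ solve~\eqref{eq:prof}.
\end{proof}

\begin{proposition}\label{prop:all}
For every $\beta\in(0,1]$ there is a profile with $c=2+\beta^2/100$ and $G_0>\beta/6$.
\end{proposition}

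\begin{proof}
Write $c=2+\epsilon$, and take $\eta\le\beta^2/300$ as small as required in Section~\ref{sec:comp}. Define
\[
TG=c-S\,\big(1-\xi+L[G]\big),\qquad S=\frac{c-1}{\frac12+\int_0^1L[G]} .
\]
Then $TG\le c$, and $TG$ has mean one. If $G\le c$, then $A=\int_\xi^1(G-1)\le c-1$. By~\eqref{eq:Lbound}, $TG\ge-M$ for a constant $M$ independent of $G$. Thus $T$ preserves the convex set $\{\int_0^1G=1,\ -M\le G\le c\}$. Schauder's theorem and Lemma~\ref{lem:L} give a truncated profile with the prescribed value of $c$.

It remains to show that the truncation is inactive. By~\eqref{eq:I},
\begin{equation}\label{eq:Qc}
Q=G_0-\tfrac12G_0^2+\epsilon+\tfrac12\epsilon^2,\qquad \epsilon+\tfrac12\epsilon^2\le0.01005\,\beta^2 .
\end{equation}
Suppose that $G_0\le\beta/6$. Then~\eqref{eq:Qc} gives $Q<\beta/5$. But $\int_{1/6}^1(g-1)\log g\,dg=0.316\ldots$ and $\min(1+\beta,2-\beta)\le\frac32$, so~\eqref{eq:II} gives $Q>\beta/5$. Hence $G_0>\beta/6$. Now~\eqref{eq:III} and~\eqref{eq:Qc} yield
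\[
G\ge\tfrac12G_0^2-0.01005\,\beta^2>\beta^2/300\ge\eta .\qedhere
\]
\end{proof}

For small $\beta$ we can prescribe the order of vanishing instead.

\begin{proposition}\label{prop:small}
For all sufficiently small $\beta$ there is a profile with $G_0=\beta/2$ and $c\ge2+\beta/5$. Regarded as even functions of $y=\pm e^s$, both $\Theta$ and $G$ are smooth on $\R$, and $\Theta''(0)>0$.
\end{proposition}

\begin{proof}
Take $\eta=\beta/4$, and let $\mathcal C$ be the set of $G\in C[0,1]$ of mean one with $\beta/4+\xi/5\le G\le4$. For $G\in\mathcal C$ we have $A\le\xi$. Hence $\beta A_+/G\le\min(4\xi,5\beta)$ and
\[
|d(\xi,\xi')|\ge\max\Big(\frac14\Big|\log\frac{\xi}{\xi'}\Big|,\ \frac{|\xi-\xi'|}{5\beta}\Big).
\]
Since $\sum_{j\ge1}\alpha_j=2^{-\beta}/(1-\beta)-1=O(\beta)$, formula~\eqref{eq:k} gives $k\le e^{-\sigma}\mathbf 1_{\{\sigma>0\}}+C\beta e^{-|\sigma|}$. Therefore
\[
L[G]\le C\beta,\qquad L[G](\xi)\le\int_0^\xi(\xi'/\xi)^{1/4}d\xi'+C\beta^2=\tfrac45\xi+C\beta^2 .
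\]
Define $TG=\beta/2+S(\xi-L[G])$, with $S$ chosen so that $TG$ has mean one. Then $S=2+O(\beta)\in[1,3]$, and $\beta/2+\xi/5-3C\beta^2\le TG\le4$. For small $\beta$ the map $T$ preserves $\mathcal C$, and its fixed point gives a profile.

As $\int_0^1(g-1)\log g\,dg=\frac34$, inequality~\eqref{eq:II} gives $Q\ge(\frac34-o(1))\beta$. By~\eqref{eq:I} we get $(c-1)^2\ge1+(\frac12-o(1))\beta$, and so $c\ge2+\beta/5$.

Let $U$ be the velocity generated by $\Theta$ through~\eqref{eq:ux}, and put $g=\beta/G-2$, so that $g(0)=0$. In the variable $y$,
\[
G(y)=c+\int_0^1U'(zy)\,dz,\qquad
\Theta'(y)=Cy\,\big(2+g(y)\big)\exp\int_0^1g(zy)\,\frac{dz}z
\]
with $C>0$. By Lemma~\ref{lem:reg}, $\Theta$ is $C^1$ and grows like $|y|^h$ with $h<\beta$. Moreover $U'$ is a multiple of $\Lambda^\beta\Theta$, and $\beta<\frac12$. Thus $\Theta\in C^\varsigma_{\rm loc}$ with $\varsigma\ge1$ implies $G\in C^{\varsigma-1/2}_{\rm loc}$, and then $\Theta\in C^{\varsigma+1/2}_{\rm loc}$. Smoothness follows by iteration.
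\end{proof}

\section{Breakdown for the transport equation}\label{sec:break}
In both parts of this section we cut off the profile by setting
\[
\Theta_R(y)=\int_0^{y}\chi(z/R)\,\Theta'(z)\,dz .
\]

\subsection{The inviscid equation}
\begin{theorem}\label{thm:holder}
Let $0<\beta\le1$, $\nu=0$ and $h=\beta/(2+\beta^2/100)$. There is an even, nonnegative, compactly supported datum $\theta_0$, nonincreasing on $[0,\infty)$ and smooth away from $0$, with a solution $\theta$ on a finite interval $[0,T)$ such that:
\begin{enumerate}
\item $[\theta(t)]_{C^\alpha}\to\infty$ as $t\to T$, for every $\alpha\in(h,1]$;
\item for each $T'<T$, $\theta$ is the uniform limit on $[0,T']\times\R$ of $C^\infty$ solutions. Their data are even, nonnegative, nonincreasing on $[0,\infty)$, and bounded above by $\theta_0$.
\end{enumerate}
If $\beta=1$, then $\theta(t)\in C^{1,\delta}$ for some $\delta>0$ and all $t<T$.
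\end{theorem}

\begin{proof}
Take the profile $(a,\mu,G)$ of Proposition~\ref{prop:all}. It has $\beta<n<6$ and $h<\beta/2$. Put
\[
W=a\,\Theta^{1/4},\qquad V=\beta G^{-1}\Theta^{-1/4},
\]
so that $VW=\mu$. By Lemma~\ref{lem:reg}, $W$ decays exponentially at both ends, and all derivatives of $\log V$ and $\log W$ are bounded. Substituting $b=a+W\zeta$ in~\eqref{eq:resc} gives~\eqref{eq:abs} with
\begin{gather*}
\cL=-D-\frac\beta4-B,\qquad D=G\partial_s,\qquad B\zeta=V\,\Gamma*(W\zeta),\\
N(\zeta)=-\big(\Gamma*(W\zeta)\big)\Big(\zeta'+\frac{5\beta}{4G}\zeta\Big).
\end{gather*}
We apply Lemma~\ref{lem:stable} with $Y=L^2(ds/G)$, $\mathcal D=C_c^\infty(\R)$ and $Z=H^2$, normed by $\|\zeta\|_Z^2=\|\zeta\|_Y^2+\|D^2\zeta\|_Y^2$.

\emph{Verification of \textup{(H1)}.} The operator $D$ is skew-adjoint on $Y$, so it suffices to show that $B$ is bounded and that $B+B^*$ is compact.

The kernel $V(s)\Gamma_1(s-s')W(s')$ is square integrable. For $s>0$ this holds because $V\asymp e^{-hs/4}$. For $s<0$ we have $V\asymp e^{-ns/4}$ and $W\asymp e^{(5n/4-\beta)s}$. There we use $|\Gamma_1(\sigma)|\le Ce^{p\sigma}$, where
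\[
n/4<p<\min(2,\,5n/4-\beta).
\]
The contribution of $\Gamma_0$ is bounded, because $\Gamma_0$ has compact support and a bounded Fourier transform. If $\beta<1$ it is compact, as one sees by approximating $\Gamma_0$ in $L^1$ by bounded functions. If $\beta=1$, then $\Gamma_0$ is odd, so the symmetrized kernel is $O(\mu(s)\mathbf 1_{\{|s-s'|\le2\}})$ and hence square integrable.

\emph{Verification of \textup{(H2)}.} The operators $[\partial_s,B]$ and $G^2BG^{-2}$ are sums of operators of the same form as $B$, with $V$ and $W$ multiplied by bounded smooth functions having bounded derivatives. Hence
\[
D^2B\zeta=G^2BG^{-2}D^2\zeta+O_Y(\|\zeta\|_{H^1}),
\]
and $G^2BG^{-2}$ has compact symmetric part. By compactness and interpolation,
\[
|\langle B\zeta,\zeta\rangle_Z|\le\delta\|\zeta\|_Z^2+C_\delta\|\zeta\|_Y^2\quad\text{for every }\delta>0 .
\]
Estimate~\eqref{eq:Gamma} gives $\|N\|_Y\le C\|\zeta\|_Z^2$. After one integration by parts in the highest derivative, it also gives $|\langle N,\zeta\rangle_Z|\le C\|\zeta\|_Z^3$. This proves the two inequalities in (H2). Existence for small data follows from them by the usual mollification argument. Uniqueness and continuity follow from the energy estimate in $Y$ for a difference of two solutions.

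\emph{The singular solution.} Let $\zeta_*=(\Theta_R/\Theta-1)\Theta^{-1/4}$, which tends to zero in $Z$ as $R\to\infty$. Lemma~\ref{lem:stable} gives a solution $b$ of~\eqref{eq:resc} with $\|\zeta(\tau)\|_Z$ decaying exponentially. Define $\vartheta$ by~\eqref{eq:unscale}.

Its datum differs from $\Theta_R$ by a small smooth function supported in a fixed compact subset of $\R\setminus\{0\}$. So $\vartheta_0$ is nondecreasing on $[0,\infty)$ and eventually constant. We set $\theta=C_\beta^{-1}(\vartheta_0(\infty)-\vartheta)$.

By~\eqref{eq:ell} we have $\ell\asymp e^{-c\tau}$. Since $c>1$, the time $T=t(\infty)$ is finite. Finally
\[
\theta(t,0)-\theta(t,\ell)=C_\beta^{-1}e^{-\beta\tau}b(\tau,0)\asymp\ell^{\,h},
\]
which proves (1).

\emph{Smooth approximations.} For small $p>0$ our solution of~\eqref{eq:log} lies in the space $\{f:\cosh(ps)f\in H^2\}$ at all times $t<T$. If $\beta=1$, this implies that $\vartheta_x$ is H\"older continuous.

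By~\eqref{eq:Gamma} and the energy estimates used above, \eqref{eq:log} is locally well posed in this weighted space, and higher regularity persists. The data
\[
\vartheta_{0,j}(x)=\int_0^x\big(1-\chi(jz)\big)\,\vartheta_0'(z)\,dz
\]
converge to $\vartheta_0$ in the corresponding weighted $H^i$ norms, for every $i$. For large $j$ their solutions therefore exist on $[0,T']$ and converge to $\vartheta$. They are smooth in $s$. Their derivatives $\mu[\,\cdot\,]$ are transported at bounded speed, and so remain compactly supported in $s$. Thus they are constant near $x=0$ and near infinity, and they give the solutions required in (2).
\end{proof}

\begin{corollary}\label{cor:SV}
Let $0<\beta\le1$ and $h<\alpha\le1$. Smooth inviscid solutions on $[0,1]$, with $0\le\theta_0\le1$ supported in $[-1,1]$, obey no bound on $[\theta(1)]_{C^\alpha}$. Nor does such a bound hold uniformly in a vanishing viscosity. Since $h<\beta/2$, the estimate conjectured in~\cite{SV} is false.
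\end{corollary}

\begin{proof}
Choose $T'\in[T/2,T)$ close to $T$, and then a good approximation in Theorem~\ref{thm:holder}(2). Apply the symmetry $\theta\mapsto T'\lambda^{-\beta}\theta(T't,\lambda x)$, with $\lambda$ large and independent of $T'$. For the second assertion, recall that a smooth compactly supported solution is the limit of the viscous solutions with the same datum, by the standard energy estimate for their difference.
\end{proof}

\subsection{The dissipative equation}
\begin{theorem}\label{thm:diss}
There is $\beta_0>0$ with the following property. If $0<\beta<\beta_0$, $\nu>0$ and $0<\gamma\le\frac\beta2+\frac{\beta^2}{25}$, then there is an even nonnegative $\theta_0\in C_c^\infty(\R)$ whose solution is smooth on a finite interval $[0,T)$ and satisfies $\|\theta_x(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{theorem}

\begin{proof}
By the symmetry $(\theta,\nu)\mapsto(\lambda\theta(\lambda t,x),\lambda\nu)$, it suffices to treat one small value of $\nu$. Take the profile of Proposition~\ref{prop:small}. Then $\gamma<\beta(1-1/c)$, so that $\rho=\beta(c-1)-c\gamma$ is positive. Write
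\[
\vartheta_x=e^{(c-\beta)\tau}(\Theta'+\zeta)(\tau,y),\qquad y=e^{c\tau}x,\qquad dt=e^{\beta(1-c)\tau}d\tau .
\]
Let $w=yG$, and let $U[\zeta]$ be the odd velocity obtained by putting $\zeta$ in place of $\vartheta_x$ in~\eqref{eq:ux}. The differentiated equation takes the form~\eqref{eq:abs}, with
\begin{align*}
\cL\zeta&=-(w\zeta)_y+\beta\zeta-\big(U[\zeta]\,\Theta'\big)_y,\\
N&=-\big(U[\zeta]\,\zeta\big)_y-\nu e^{-\rho\tau}\Lambda^\gamma(\Theta'+\zeta).
\end{align*}
Fix $q\in(h,\beta)$, and let $\cX^i$ be the space of odd functions with
\[
\|\zeta\|_i^2=\sum_{j\le i}\int|\partial^j\zeta|^2\psi_j\,dy<\infty,\qquad\psi_j\asymp\jy^{1-2q+2j}.
\]
Lemma~\ref{lem:reg} gives $|\partial^j\Theta|\le C_j\jy^{h-j}$, so $\Theta'$ belongs to every $\cX^i$. We apply Lemma~\ref{lem:stable} with $Y=\cX^2$, $Z=\cX^3$, and with $\mathcal D$ the odd functions in $C_c^\infty$.

\emph{The local terms.} In the energy estimate for $\partial^j\zeta$, the coefficient of $|\partial^j\zeta|^2\psi_j$ is
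\[
\beta-\big(j+\tfrac12\big)w'+\frac{w\psi_j'}{2\psi_j}.
\]
Take $\psi_j$ to be $\jy^{1-2q+2j}$ times a positive, even, smooth factor that is constant near $0$ and near infinity. The coefficient then tends to $\beta-cq<0$ at infinity. At zero it equals $\beta-(j+\frac12)\beta/2$, which is negative for $j\ge2$. Since $w>0$ for $y>0$, we can make it uniformly negative for $j\ge2$ by letting the factor decrease fast enough in between.

The other commutator terms contain a lower derivative of $\zeta$, with a relative coefficient $\jy^{i-1}\partial^iw$, $i\ge2$, that tends to zero at infinity. By Rellich's theorem these terms give compact forms on $\cX^2$ and $\cX^3$. So do the terms with $j\le1$ on bounded intervals.

\emph{The nonlocal terms.} We claim that
\begin{equation}\label{eq:U}
|\partial^{j+1}U[\zeta](y)|\le C\jy^{q-\beta-j}\|\zeta\|_j .
\end{equation}
For $j=0$ or bounded $y$, use the Cauchy--Schwarz inequality and $0<q<\beta<\frac12$. Otherwise split $\zeta$ smoothly at the radius $|y|/4$. On the outer part let the derivatives fall on $\zeta$. On the inner part let them fall on the kernel, and use $\int_{|z|<|y|}|\zeta|\le C\jy^q\|\zeta\|_0$.

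By~\eqref{eq:U} and dominated convergence, the map $\zeta\mapsto(U[\zeta]\Theta')_y$ sends weakly convergent sequences in $\cX^i$ to strongly convergent ones. Thus it is compact. This proves (H1), and also the bound $\langle\cL\zeta,\zeta\rangle_Z\le-2\kappa\|\zeta\|_Z^2+C\|\zeta\|_Y^2$ for some $\kappa\in(0,\rho)$. Estimate~\eqref{eq:U} and an integration by parts also give
\[
\|(U[\zeta]\zeta)_y\|_Y\le C\|\zeta\|_Z^2,\qquad|\langle(U[\zeta]\zeta)_y,\zeta\rangle_Z|\le C\|\zeta\|_Z^3 .
\]

\emph{The dissipation.} Split the kernel of $\Lambda^\gamma$ using $\chi$. The far part is a multiple of the identity plus convolution with a kernel whose $j$th derivative is $O(\jy^{-1-\gamma-j})$. It is bounded on $\cX^i$, by the splitting used for~\eqref{eq:U} and Young's inequality.

The near part $\Lambda_0$ maps $\cX^{i+1}$ to $\cX^i$. It satisfies $f\Lambda_0f\ge\frac12\Lambda_0(f^2)$ pointwise, and $|\Lambda_0\psi_j|\le C\psi_j$. Hence $\langle\Lambda^\gamma\zeta,\zeta\rangle_Z\ge-C\|\zeta\|_Z^2$, and likewise in $Y$. Now (H2) follows as in the proof of Theorem~\ref{thm:holder}.

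\emph{Conclusion.} Take $\zeta_*=\Theta_R'-\Theta'$, which tends to zero in $Z$ as $R\to\infty$. Lemma~\ref{lem:stable} gives a global solution with $\zeta(\tau)\to0$ in $Z$. The initial derivative $\Theta'+\zeta(0)$ is odd and belongs to $C_c^\infty$. It is nonnegative for $y>0$, because $\Theta''(0)>0$ and the correction is a small element of a fixed finite-dimensional space. It therefore comes from a datum $\theta_0$ of the stated kind.

Smoothness persists by the same energy estimates in $\cX^i$. Finally, $T=1/(\beta(c-1))$ is finite, and $\|\theta_x\|_{L^\infty}\asymp e^{(c-\beta)\tau}\to\infty$.
\end{proof}

\section{Future Work and Conclusions}\label{sec:concl}
\subsection*{Summary}
The exponent $\beta/2$ is sharp for profiles of the Liouville equation, but it is not an a priori bound for~\eqref{eq:main} for any $\beta\le1$. For small $\beta$ it is not the threshold for dissipation either.

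\subsection*{Open questions}
We do not settle the dissipative problem for $\beta=1$ and $\frac12\le\gamma<1$. The profile of Proposition~\ref{prop:all} vanishes at the origin to an order $n\in(1,6)$ that need not be an even integer. The dissipative argument requires a smooth profile, such as those computed in~\cite{WLGB,Wang}.

We also do not treat $1<\beta<2$, where $k$ has a power singularity that the entropy does not control. Finally, the constant $1/100$ is not optimal, and we do not know whether an a priori bound holds for some smaller H\"older exponent.

\appendix
\section{Proof of Lemma~\ref{lem:kernel}}\label{app:kernel}
\begin{proof}[Proof of \textup{(a)}]
For $\beta=1$ equality holds, since the first term in~\eqref{eq:Kprime} is odd. Let $\beta<1$, and put
\[
Q_b=\iint_{s>s'}e^{-b(s-s')}\mu(s)\mu(s')\,ds\,ds'=\frac1{2\pi}\int\frac{b\,|\hat\mu(\omega)|^2}{b^2+\omega^2}\,d\omega .
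\]
Then $Q_b$ decreases with $b$, while $bQ_b$ increases. With $b_j=2j-1+\beta$, formula~\eqref{eq:k} gives
\begin{align*}
\int\mu\,(k*\mu)&=\sum_{j\ge1}\big(\alpha_{j-1}Q_{b_j}+\alpha_jQ_{2j}\big),\\
-\int\mu\,(K'*\mu)&=\sum_{j\ge1}\big(\alpha_{j-1}b_jQ_{b_j}-2j\alpha_jQ_{2j}\big).
\end{align*}
The bound with $1+\beta$ follows from $b_1=1+\beta$ and $b_{j+1}Q_{b_{j+1}}-2jQ_{2j}\le(1+\beta)Q_{b_{j+1}}$.

The bound with $2-\beta$ holds term by term. Write $J=2j$, $\delta=1-\beta$ and $b=J-\delta$. We need
\[
(J-1-2\delta)\,\alpha_{j-1}Q_b\le(J+1+\delta)\,\alpha_jQ_J .
\]
Use $\alpha_j=\alpha_{j-1}(b-1)b/(J(J+1))$ and $Q_J\ge bQ_b/J$. The right side, divided by $\alpha_{j-1}Q_b$, is then at least
\[
\frac{(J^2-(1+\delta)^2)\,b^2}{J^2(J+1)}\ge\frac{b^2-(1+\delta)^2}{J+1}=J-1-2\delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Put $r=e^{-|s|}$ and $v=\sqrt{1-r^2}$. We first show that $\frac{2-\beta}\beta(K(-s)-1)\le M(s)$, where
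\[
M(s)=\begin{cases}\dfrac{\artanh r}r-1+\dfrac{r^2}{24},&s>0,\\[8pt]
\artanh r-r+\dfrac{r^3}{24}-v^2,&s<0.\end{cases}
\]
For $s>0$ we compare Taylor coefficients. The number $\frac{2-\beta}\beta(2j+1)\alpha_j$ is at most $\frac98$ for $j=1$. For $j\ge2$ it is at most $(2-\beta)(1+\beta)(2+\beta)(3+\beta)/24$, which increases to $1$ on $(0,1]$. For $s<0$ we have $K(-s)=r^{1+\beta}K(s)$. The bound then follows from the first case and from $1-r^{1+\beta}\ge\frac{1+\beta}2v^2$.

Next, the tangent lines to $-\log g$ and $g\log g$ show that, for all $p,z>0$,
\[
(g-1)\log g\ge(\log p+1-z)-(p-1-\log z)\,g .
\]
It therefore suffices to find $\phi,p,z$ such that
\begin{equation}\label{eq:cert}
\phi-\phi'=p-1-\log z,\qquad M+\phi\le\log p+1-z .
\end{equation}

For $s>0$ take $p=\frac25+\frac3{5v}$, $z=v$ and
\[
\phi=\frac35\Big(\frac{\arcsin r}r-1\Big)+\sum_{j\ge1}\frac{r^{2j}}{2j(2j+1)} .
\]
This function decreases in $s$. Since $\phi-\phi'=\partial_r(r\phi)$, the equation in~\eqref{eq:cert} holds. The inequality reduces to
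\[
\frac{r^2}{24}+\frac35\Big(\frac{\arcsin r}r-1\Big)\le1-v+\log\frac{3+2v}5 .
\]
Now $\arcsin(r)/r=\int_0^\infty(1+2\lambda v+\lambda^2)^{-1}d\lambda$ is convex in $v$, and $r^2\le2(1-v)$. Thus the left side is at most $(\frac1{12}+\frac35(\frac\pi2-1))(1-v)\le0.43(1-v)$. By concavity the right side is at least $(1+\log\frac35)(1-v)\ge0.48(1-v)$.

For $s<0$ take $p=\frac4{3v}$, $z=\frac v2$ and
\[
\phi=\tfrac43v+\log\tfrac2v-1-r\artanh r+\lambda_0r,\qquad\lambda_0=2-\log2+\tfrac35\big(\tfrac\pi2-1\big)<1.65 .
\]
The choice of $\lambda_0$ makes $\phi$ continuous at $s=0$. Here $\phi-\phi'=\phi-r\partial_r\phi$, and the equation in~\eqref{eq:cert} again holds. The inequality reduces to
\[
(1-r)(\artanh r-r)+\Big(\frac{r^3}{24}+\lambda_0r+\frac{11}6v\Big)+\log\frac32\le3 .
\]
Since $(1-r)r^i\le1/(ei)$, the first term is at most $e^{-1}\sum_{j\ge1}(2j+1)^{-2}<0.09$. The second is at most $(1.692^2+(11/6)^2)^{1/2}<2.5$ by Cauchy--Schwarz. The third is less than $0.41$.

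It remains to make $\phi$ monotone. We have $\phi'<0$ just to the left of $0$. If $\phi'$ has a largest negative zero $s_*$, redefine $\phi,p,z$ on $s<s_*$ to equal their values at $s_*$. Since $M$ increases on $(-\infty,0)$, condition~\eqref{eq:cert} still holds.
\end{proof}

\section{Proof of Lemma~\ref{lem:stable}}\label{app:stable}
Let $M=e^{\cL}$. By (H1), a compact perturbation of $\cL$ generates a semigroup of norm at most $e^{-\kappa\tau}$. By Duhamel's formula, the essential spectral radius of $M$ is at most $e^{-\kappa}$. Choose $\varrho\in(e^{-\kappa},1)$ such that $M$ has no spectrum of modulus $\varrho$. Let $P$ be the spectral projection for the spectrum outside that circle. It has finite rank, so by density there is a linear map $R\colon PY\to\mathcal D$ with $PR=\mathrm{id}$. Let $F$ be its range.

Let $\Phi_j$ be the solution map from time $j$ to time $j+1$. By (H2) and Duhamel's formula,
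\begin{align}
\|\Phi_j(\zeta)-M\zeta\|_Y&\le C\big(\|\zeta\|_Z^2+\nu e^{-\kappa j}\big),\label{eq:B1}\\
\|\Phi_j(\zeta)\|_Z&\le e^{-\kappa}\|\zeta\|_Z+C\big(\|\zeta\|_Y+\|\zeta\|_Z^2+\nu e^{-\kappa j}\big).\label{eq:B2}
\end{align}
The sequences $p_j\in PY$ with $\|p_j\|\le\varepsilon\varrho^j$ form a compact convex set in the product topology. Given such a sequence, define
\[
\zeta_0=\zeta_*+R(p_0-P\zeta_*),\qquad
\zeta_{j+1}=\Phi_j(\zeta_j)+R\big(p_{j+1}-Mp_j-Pe_j\big),
\]
where $e_j=\Phi_j(\zeta_j)-M\zeta_j$. Then $P\zeta_j=p_j$.

We claim that $\|\zeta_j\|_Z\le C_1\varepsilon\varrho^j$, if $C_1$ is large and then $\varepsilon$ is small. Assume this up to the index $j$. By~\eqref{eq:B1}, $\|e_i\|_Y\le C(C_1^2+1)\varepsilon^2\varrho^i\le\varepsilon\varrho^i$ for $i\le j$. Hence
\[
(1-P)\zeta_{i+1}=M(1-P)\zeta_i+O_Y(\varepsilon\varrho^i).
\]
The spectral radius of $M(1-P)$ is less than $\varrho$. Therefore $\|\zeta_j\|_Y\le C\varepsilon\varrho^j$, with $C$ independent of $C_1$. Now~\eqref{eq:B2} gives $\|\zeta_{j+1}\|_Z\le(e^{-\kappa}C_1+C)\varepsilon\varrho^j$, which closes the induction.

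Finally set
\[
\tilde p_j=-\sum_{i\ge j}(M|_{PY})^{\,j-i-1}Pe_i .
\]
The series converge uniformly, and $\|\tilde p_j\|\le C(C_1)\,\varepsilon^2\varrho^j$. Thus $(p_j)\mapsto(\tilde p_j)$ is a continuous map of our set into itself. By the Schauder--Tychonoff theorem it has a fixed point. There $p_{j+1}=Mp_j+Pe_j$, so $\zeta_{j+1}=\Phi_j(\zeta_j)$ for all $j$. This is the required solution, and (H2) bounds it between integer times.\qed

\end{document}
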